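\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\inj}[1]{\|#1\|_{\mathrm{inj}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}

\title{Uniqueness of Hartree ground states\\ via log-concavity of graph integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fr\"ohlich and Lenzmann asked in 2004 for a proof that Hartree ground states are unique for a general class of attractive interactions. We give one, in every dimension, for all radial, decreasing, energy-subcritical kernels $\Phi$ that vanish at infinity and for which $\log\Phi$ is concave in $\log|x|$. For these kernels we show that (1) the ground state of each frequency is unique and nondegenerate, and (2) there is at most one ground state of each mass, up to symmetries. The kernel need not be homogeneous, continuous, or positive definite. The proof transfers the logarithmic Brunn--Minkowski inequality from finite-dimensional integrals to the optimal constant of the variational problem.
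\end{abstract}

\section{Introduction}

This paper establishes uniqueness of ground states of the focusing Hartree equation for a class of interactions defined by a single shape condition. We begin with the problem and its history.

A large system of bosons with a weak attractive pair potential $-\Phi$ is commonly approximated by a product state. The energy of such a state is given by the Hartree functional on $H^1(\R^d)$,
\[
\cE(u)=\frac12\|\nabla u\|_2^2-\frac14Q(u,u)\,,\qquad
Q(u,v)=\iint |u(x)|^2\,\Phi(x-y)\,|v(y)|^2\dd x\dd y\,.
\]
A \emph{ground state of mass $N$} is a minimizer of $\cE$ subject to $\|u\|_2^2=N$. For some $\lambda$, it solves
\begin{equation}\label{eq:hartree}
-\Delta u+\lambda u=(\Phi*|u|^2)\,u\,.
\end{equation}
A \emph{ground state of frequency $\lambda$} minimizes the action $\cE(u)+\frac\lambda2\|u\|_2^2$ among the nonzero solutions of~\eqref{eq:hartree}. Both notions are invariant under translations and constant phases.

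For the Newton kernel $|x|^{-1}$ in $\R^3$, uniqueness was proved by Lieb~\cite{Lieb}, who used Newton's theorem to reduce~\eqref{eq:hartree} to an initial value problem. A general kernel admits no such reduction, and $\cE$ is not convex. Fr\"ohlich and Lenzmann~\cite[Problem~3]{FL}, working in $\R^3$, posed the problem of proving uniqueness at fixed mass for a general class of kernels. The companion question of nondegeneracy arises in the study of soliton dynamics~\cite{FTY}.

We answer both questions for kernels $\Phi(x)=\varphi(|x|)$, with $\varphi:(0,\infty)\to[0,\infty)$, that satisfy the following two assumptions.
\begin{enumerate}[leftmargin=4em]
\item[$(\mathsf{A})$] $\varphi$ is nonincreasing, not identically zero, and tends to $0$ at infinity. Also, $\Phi\in L^p_{\rm loc}(\R^d)$ for some finite $p\ge1$ with $p>d/4$.
\item[$(\mathsf{GC})$] $\varphi$ is \emph{geometrically concave}: $s\mapsto\log\varphi(e^s)\in[-\infty,\infty)$ is concave.
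\end{enumerate}
The integrability in $(\mathsf A)$ makes the problem energy-subcritical. For $d\le3$ it only asks that $\Phi$ be locally integrable. For smooth positive $\varphi$, assumption $(\mathsf{GC})$ says that the local decay exponent $-r\varphi'(r)/\varphi(r)$ is nondecreasing.

\subsection*{Main contributions}

\paragraph*{Uniqueness and nondegeneracy.}
Under $(\mathsf A)$ and $(\mathsf{GC})$, we prove that every frequency $\lambda>0$ has exactly one ground state up to phase and translation (Theorem~\ref{thm:freq}), and that it is nondegenerate (Theorem~\ref{thm:nondeg}). We also prove that every mass has at most one ground state up to the symmetries of the problem (Theorem~\ref{thm:mass}).

The class includes the Gaussian and exponential kernels, the square well $\mathbf 1_{|x|\le1}$, and every other nonzero radial log-concave kernel that vanishes at infinity. It includes $(1+|x|^a)^{-b}$ for all $a,b>0$, and hence the soft-core Coulomb and van der Waals kernels. It includes $|x|^{-\gamma}$ for $0<\gamma<\min\{d,4\}$, as well as the product of this kernel with any of the preceding ones.

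\paragraph*{A transfer principle for log-concavity.}
The optimal constant of the Hartree problem is the largest overlap of a nonnegative tensor with a product state. We show that such an overlap is log-concave in a parameter whenever a family of finite contractions of the tensor is (Theorem~\ref{thm:transfer}). In our case the contractions are integrals over graphs, and their log-concavity follows from the logarithmic Brunn--Minkowski inequality.

This gives uniqueness for the following reason. The logarithm of the optimal constant is a supremum of smooth functions. If it is also concave, then it is differentiable wherever the supremum is attained, and all maximizers yield the same derivative. We construct enough perturbations for these derivatives to determine the maximizer.

\paragraph*{Organization.}
Section~\ref{sec:background} sets up the variational problem. Sections~\ref{sec:graph} and~\ref{sec:tensor} contain the two general tools, and Section~\ref{sec:hartree} combines them. Proofs are collected in the appendices.

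\subsubsection*{Related work}

For the Newton kernel, nondegeneracy was proved in~\cite{Lenzmann,WW}, and perturbative extensions appear in~\cite{Xiang,Li}. The closest results to ours are very recent. Uniqueness and nondegeneracy for Riesz kernels $|x|^{-\gamma}$ are proved, in various parameter ranges, in~\cite{GY,FLZ,XZZ,Choquard}. The three-dimensional Yukawa kernel at fixed mass is treated in~\cite{Yukawa}. Several of these works also cover other nonlinearities, or all positive solutions, which we do not. Each concerns an explicit family of kernels, whereas $(\mathsf{GC})$ defines an infinite-dimensional class containing both families. We claim no novelty for those two special cases.

The logarithmic Brunn--Minkowski inequality was conjectured by B\"or\"oczky, Lutwak, Yang and Zhang~\cite{BLYZ} and proved in the preprint~\cite{OpenAI}, which comes with a Lean formalization. Its connection with independent dilations of slabs is due to Saroglou~\cite{Saroglou}. For log-concave $\Phi$, our Proposition~\ref{prop:graph} is a form of the Gaussian $(B)$-theorem of Cordero-Erausquin, Fradelizi and Maurey~\cite{CFM}.

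Both lemmas behind the transfer principle are known in finite dimensions. For the recovery of the injective norm from symmetrized tensor powers, see Weinbrenner et al.~\cite{WRGYG}. Multiplicativity for nonnegative tensors is due to Zhu, Chen and Hayashi~\cite{ZCH}. The idea of controlling a second moment over random graphs by a multiplicative norm comes from Galanis, \v Stefankovi\v c and Vigoda~\cite{GSV}. In physics, the link between large graphs and ground states goes back to Lipatov~\cite{Lipatov}.

\section{Background on the Hartree functional}\label{sec:background}

We assume $(\mathsf A)$ throughout. Functions are complex-valued unless stated otherwise, and $\hat u$ is the unitary Fourier transform. For $\lambda>0$, write $H_\lambda=-\Delta+\lambda$ and $\langle u,w\rangle_\lambda=\langle H_\lambda u,w\rangle$, with associated norm $\|\cdot\|_\lambda$ on $H^1$.

Put $q=4p/(2p-1)$. Then $q>2$, and $q<2d/(d-2)$ if $d\ge3$. Given $\varepsilon>0$, choose $\rho$ with $\varphi(\rho)\le\varepsilon$. Splitting $\Phi$ at radius $\rho$ and applying Young's inequality gives
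\begin{equation}\label{eq:young}
\iint|f(x)|\,\Phi(x-y)\,|g(y)|\dd x\dd y\le\|\Phi\mathbf 1_{|x|\le\rho}\|_p\,\|f\|_{q/2}\|g\|_{q/2}+\varepsilon\,\|f\|_1\|g\|_1\,.
\end{equation}
By the Sobolev embedding, the constant
\[
S(\lambda)=\sup\{Q(u,v):\|u\|_\lambda=\|v\|_\lambda=1\}
\]
is finite and positive. A pair $(u,v)$ attaining it is called a \emph{maximizing pair at $\lambda$}. Since $\Phi$ need not be positive definite, it is not clear in advance that one can take $u=v$. This will follow from uniqueness.

Let $u^*$ denote the symmetric decreasing rearrangement of $|u|$. The Riesz and P\'olya--Szeg\H o inequalities give $Q(u,v)\le Q(u^*,v^*)$ and $\|u^*\|_\lambda\le\|u\|_\lambda$. We also use Lieb's strict rearrangement inequality~\cite[Theorem~3.9]{LL} for the heat kernel: if $0\le f\in L^2$, then $\langle f,e^\Delta f\rangle\le\langle f^*,e^\Delta f^*\rangle$, with equality only if $f$ is a translate of $f^*$.

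\begin{lemma}[Maximizing pairs]\label{lem:pairs}
For every $\lambda>0$ there is a maximizing pair with $u=u^*$ and $v=v^*$. Every maximizing pair satisfies
\begin{equation}\label{eq:EL}
S(\lambda)\,H_\lambda u=(\Phi*|v|^2)\,u\,,
\end{equation}
and $e^{\delta|x|}u\in L^2$ for some $\delta>0$. The same holds with $u$ and $v$ exchanged.
\end{lemma}

The proof is standard and is given in Appendix~\ref{app:background}.

\section{Graph integrals with geometrically concave kernels}\label{sec:graph}

Write $h_K$ for the support function of a convex body $K$. Our geometric input is the following.

\begin{theorem}[Logarithmic Brunn--Minkowski inequality, {\cite[Theorem~1.1]{OpenAI}}]\label{thm:logBM}
Let $K,K'\subset\R^D$ be origin-symmetric convex bodies and let $\theta\in[0,1]$. Then
\[
\vol\bigl\{X:\langle X,\zeta\rangle\le h_K(\zeta)^{1-\theta}h_{K'}(\zeta)^\theta\text{ for all }\zeta\ne0\bigr\}\ge(\vol K)^{1-\theta}(\vol K')^\theta\,.
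\]
\end{theorem}

We combine it with Pr\'ekopa's theorem~\cite{Prekopa}, which states that marginals of log-concave functions are log-concave.

\begin{proposition}[Log-concavity in the Gaussian scales]\label{prop:graph}
Assume $(\mathsf{GC})$. Let $A_1,\dots,A_m$ and $B_1,\dots,B_k$ be linear maps $\R^D\to\R^d$, with $\bigcap_j\ker A_j=\{0\}$ and each $B_i$ surjective. Suppose that
\[
I(a)=\int_{\R^D}\exp\Bigl(-\sum_{j=1}^m e^{-a_j}|A_jX|^2\Bigr)\prod_{i=1}^k\Phi(B_iX)\dd X
\]
is finite for all $a\in\R^m$. Then $I$ is log-concave.
\end{proposition}

The proof, in Appendix~\ref{app:graph}, approximates $\varphi$ by products of truncated powers. Each factor is a mixture of indicators of balls whose log-radius has a log-concave law.

\begin{remark}
In our application, $X$ lists the positions in $\R^d$ of the vertices of a graph, and each $A_jX$ and $B_iX$ is a real linear combination of these positions. If $d$ is even, the convex bodies in the proof are then unit balls of complex norms. In that case the earlier theorem of Rotem~\cite{Rotem} can replace Theorem~\ref{thm:logBM}.
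\end{remark}

\section{Injective norms of nonnegative tensors}\label{sec:tensor}

Let $\Omega$ be a Euclidean space. The \emph{injective norm} of $T\in L^2(\Omega^4)$ is
\[
\inj T=\sup\Bigl\{\Bigl|\int T(y_1,\dots,y_4)\prod_{i=1}^4g_i(y_i)\dd y\Bigr|:\|g_1\|_2=\dots=\|g_4\|_2=1\Bigr\}\,.
\]
If $T\ge0$, one may restrict to $g_i\ge0$. For such $T$ and four permutations $\pi=(\pi_1,\dots,\pi_4)$ of $\{1,\dots,n\}$, define the contraction
\[
Z_\pi(T)=\int_{\Omega^{4n}}\prod_{k=1}^nT(y_{1,k},\dots,y_{4,k})\,T(y_{1,\pi_1(k)},\dots,y_{4,\pi_4(k)})\dd y\,.
\]
By Cauchy--Schwarz, $0\le Z_\pi(T)\le\|T\|_2^{2n}$. Let $\E_n$ denote the average over all $(n!)^4$ choices of $\pi$.

\begin{lemma}[Average contraction]\label{lem:first}
If $0\le T\in L^2(\Omega^4)$, then $(\E_nZ_\pi(T))^{1/(2n)}\to\inj T$ as $n\to\infty$.
\end{lemma}

For tensors $T$ on $\Omega$ and $T'$ on $\Omega'$, let $T\boxtimes T'$ be the tensor on $\Omega\times\Omega'$ whose value at $((y_i,y_i'))_{i\le4}$ is $T(y)\,T'(y')$.

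\begin{lemma}[Multiplicativity]\label{lem:mult}
For nonnegative square-integrable $T$ and $T'$,
\[
Z_\pi(T\boxtimes T')=Z_\pi(T)\,Z_\pi(T')\,,\qquad\inj{T\boxtimes T'}=\inj T\,\inj{T'}\,.
\]
\end{lemma}

An average of log-concave functions need not be log-concave, so Lemma~\ref{lem:first} alone does not pass log-concavity from $Z_\pi$ to the norm. Lemma~\ref{lem:mult} supplies the higher moments needed to do so.

\begin{theorem}[Transfer principle]\label{thm:transfer}
Let $T,T_0,T_1\in L^2(\Omega^4)$ be nonnegative. If $Z_\pi(T)^2\ge Z_\pi(T_0)\,Z_\pi(T_1)$ for all $n$ and $\pi$, then $\inj T^2\ge\inj{T_0}\inj{T_1}$.
\end{theorem}

These three statements are proved in Appendix~\ref{app:tensor}.

\section{Application to Hartree ground states}\label{sec:hartree}

From here on, both $(\mathsf A)$ and $(\mathsf{GC})$ are in force. The argument has four steps, with proofs in Appendix~\ref{app:hartree}.
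\begin{enumerate}
\item Perturb the kinetic energy, and show that the optimal constant is log-concave in the perturbation and the log-frequency, up to a quadratic correction (Proposition~\ref{prop:concave}).
\item Read off the maximizer from the first derivatives (Theorem~\ref{thm:freq}).
\item Obtain nondegeneracy from the second derivatives (Theorem~\ref{thm:nondeg}).
\item Compare different frequencies to treat the mass constraint (Theorem~\ref{thm:mass}).
\end{enumerate}

\subsection{Concavity of the optimal constant}

Fix a real function $\chi\in C_c^\infty(\R)$. For $\omega\ge1$ and $t\in\R$, set
\[
m_t(\omega)=\frac1{\Gamma(1/2)}\int_\R(e^b\omega)^{1/2}\exp\bigl(-e^b\omega+t\chi(b)\bigr)\dd b\,,\qquad\dot m=\partial_tm_t\big|_{t=0}\,.
\]
This is an average of $e^{t\chi}$ against a probability measure. Hence $m_0=1$ and $|\log m_t|\le|t|\,\|\chi\|_\infty$, and $t\mapsto m_t$ is smooth in the supremum norm. For $\lambda=e^\ell$, define the isomorphism
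\[
R_{\ell,t}=m_t(H_\lambda/\lambda)\,H_\lambda^{-1/2}:L^2\to H^1\,.
\]
Substituting $b=a+\ell$ writes it as a superposition of heat operators at times $e^a$. It is therefore convolution with the positive kernel
\begin{equation}\label{eq:kernel}
R_{\ell,t}(z)=c_d\int_\R\exp\Bigl(\frac{1-d}2\,a-e^{a+\ell}+t\chi(a+\ell)\Bigr)\exp\Bigl(-\frac{e^{-a}|z|^2}4\Bigr)\dd a\,,
\end{equation}
where $c_d>0$ depends only on $d$. The perturbed optimal constant is
\[
\Sigma(\ell,t)=\sup\{Q(R_{\ell,t}\,g,R_{\ell,0}\,h):\|g\|_2=\|h\|_2=1\}\,,\qquad\text{so that }\Sigma(\ell,0)=S(e^\ell)\,.
\]

\begin{proposition}[Concavity]\label{prop:concave}
There exist $t_0,C>0$, depending on $\chi$, such that $\sigma(\ell,t)=\log\Sigma(\ell,t)-2Ct^2$ is concave on $\R\times(-t_0,t_0)$.
\end{proposition}

\subsection{Uniqueness at fixed frequency}

For $u,w\in H^1$, let $\mu^\lambda_{u,w}$ be the image of $(|\xi|^2+\lambda)\re(\hat u\,\overline{\hat w})\dd\xi$ under $\xi\mapsto1+|\xi|^2/\lambda$. This is a finite signed measure on $[1,\infty)$, and
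\[
\int f\dd\mu^\lambda_{u,w}=\re\langle f(H_\lambda/\lambda)u,w\rangle_\lambda
\]
for bounded real $f$. We abbreviate $\mu^\lambda_u=\mu^\lambda_{u,u}$.

\begin{lemma}[Gradient of the optimal constant]\label{lem:gradient}
The function $\sigma$ is differentiable at every point $(\ell,0)$. For every maximizing pair $(u,v)$ at $\lambda=e^\ell$,
\[
\partial_\ell\sigma(\ell,0)=-\lambda\,(\|u\|_2^2+\|v\|_2^2)\,,\qquad\partial_t\sigma(\ell,0)=2\int\dot m\dd\mu^\lambda_u\,.
\]
\end{lemma}

The left-hand sides do not depend on the pair. The next lemma shows how much this determines. Call $u\in H^1$ a \emph{profile} if it is nonnegative, nonzero and radial, and $e^{\delta|x|}u\in L^2$ for some $\delta>0$.

\begin{lemma}[Identification]\label{lem:identify}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item If a finite signed measure $\mu$ on $[1,\infty)$ satisfies $\int\dot m\dd\mu=0$ for every $\chi$, then $\mu=0$.
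\item If $u$ and $w$ are profiles with $\mu^\lambda_u=\mu^\lambda_w$, then $u=w$.
\item If $u$ is a profile, $\eta\in H^1$ is real and radial, and $\mu^\lambda_{u,\eta}=0$, then $\eta=0$.
\end{enumerate}
\end{lemma}

\begin{theorem}[Uniqueness at fixed frequency]\label{thm:freq}
Assume $(\mathsf A)$ and $(\mathsf{GC})$. For every $\lambda>0$ there is a positive symmetric decreasing function $u_\lambda$ such that the ground states of frequency $\lambda$ are exactly the functions $e^{i\alpha}u_\lambda(\cdot-y)$ with $\alpha\in\R$ and $y\in\R^d$. Moreover, $\|u_\lambda\|_\lambda^2=1/S(\lambda)$, and $S(\lambda)^{1/2}(u_\lambda,u_\lambda)$ is a maximizing pair.
\end{theorem}

\subsection{Nondegeneracy}

The linearization of~\eqref{eq:hartree} at $u_\lambda$ in real directions is the operator $L_+:H^1\to H^{-1}$ given by
\[
L_+\eta=H_\lambda\eta-(\Phi*u_\lambda^2)\,\eta-2u_\lambda\,\Phi*(u_\lambda\eta)\,.
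\]

\begin{theorem}[Nondegeneracy]\label{thm:nondeg}
Assume $(\mathsf A)$ and $(\mathsf{GC})$. For every $\lambda>0$,
\[
\ker L_+=\operatorname{span}\{\partial_1u_\lambda,\dots,\partial_du_\lambda\}\,.
\]
\end{theorem}

The nonradial directions are handled by a Perron--Frobenius argument, as in~\cite{Lenzmann}. For the radial directions, Proposition~\ref{prop:concave} forces a null vector $\eta$ to decouple from every perturbation $\chi$. This means that $\mu^\lambda_{u_\lambda,\eta}=0$.

\subsection{Uniqueness at fixed mass}

By Lemma~\ref{lem:gradient} and concavity, the ratio
\begin{equation}\label{eq:beta}
\beta(\lambda)=\frac{\lambda\|u_\lambda\|_2^2}{\|u_\lambda\|_\lambda^2}=-\frac12\,\partial_\ell\sigma(\log\lambda,0)
\end{equation}
is nondecreasing in $\lambda$. This leads to our answer to the problem of Fr\"ohlich and Lenzmann.

\begin{theorem}[Uniqueness at fixed mass]\label{thm:mass}
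Assume $(\mathsf A)$ and $(\mathsf{GC})$, and let $N>0$.
\begin{enumerate}
\item Up to phase and translation, the ground states of mass $N$ are exactly the functions $u_\lambda$ with $\|u_\lambda\|_2^2=N$ and $\cE(u_\lambda)\le0$.
\item If $\Phi$ is not a multiple of $|x|^{-2}$, then any two ground states of mass $N$ agree up to phase and translation.
\item If $\Phi$ is a multiple of $|x|^{-2}$, then they agree up to phase, translation and a dilation $u\mapsto\theta^{d/2}u(\theta\,\cdot)$.
\end{enumerate}
\end{theorem}

The dilation in the last case is unavoidable, because it maps ground states to ground states.

\section{Conclusion}

We have shown that geometric concavity of an attractive kernel suffices for uniqueness and nondegeneracy of Hartree ground states. Assumption $(\mathsf{GC})$ acts through finite-dimensional integrals, and no differential equation for the kernel is needed.

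Two questions remain outside our argument. It concerns global optimizers, so it does not decide whether~\eqref{eq:hartree} has other positive solutions under $(\mathsf{GC})$. Also, $(\mathsf{GC})$ is only a sufficient condition, and we do not characterize the kernels for which uniqueness holds.

\appendix

\section{Proofs for Section~\ref{sec:background}}\label{app:background}

\begin{proof}[Proof of Lemma~\ref{lem:pairs}]
By rearrangement, there is a maximizing sequence $(u_n,v_n)$ of symmetric decreasing functions. They are bounded in $H^1$ and obey $u_n(x),v_n(x)\le c\,|x|^{-d/2}$. By Rellich's theorem and $q>2$, a subsequence converges weakly in $H^1$ and strongly in $L^q$ to some $(u,v)$. Since $\varepsilon$ in~\eqref{eq:young} is arbitrary, $Q(u,v)=S(\lambda)$. The norms of $u$ and $v$ are at most $1$, and so they equal $1$. Equation~\eqref{eq:EL} is the Euler--Lagrange equation.

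For the decay, let $(u,v)$ be any maximizing pair and put $U=(\Phi*|v|^2)/S(\lambda)$. Suppose $w\in H^1$ vanishes on $\{|x|\le r\}$, and apply~\eqref{eq:young} to $|w|^2$ and $|v|^2$. Only the values of $v$ on $\{|y|\ge r-\rho\}$ enter the first term. Choosing $\varepsilon$ small and then $r$ large, we get $\int U|w|^2\le\frac12\|w\|_\lambda^2$ for all such $w$.

Let $F=\min\{(e^{\delta(|x|-r)}-1)_+,M\}$, so that $|\nabla F|\le\delta(F+1)$. Testing~\eqref{eq:EL} with $F^2u$ gives $\|Fu\|_\lambda^2=\int U|Fu|^2+\int|\nabla F|^2|u|^2$. Hence
\[
\tfrac\lambda2\,\|Fu\|_2^2\le2\delta^2\,(\|Fu\|_2^2+\|u\|_2^2)\,.
\]
With $\delta^2=\lambda/8$ this reads $\|Fu\|_2\le\|u\|_2$. Now let $M\to\infty$.
\end{proof}

\section{Proofs for Section~\ref{sec:graph}}\label{app:graph}

\begin{proof}[Proof of Proposition~\ref{prop:graph}]
\textbf{Indicators of balls.} Let $C_1,\dots,C_M:\R^D\to\R^d$ be linear maps with trivial common kernel. For $\tau\in\R^M$, the set
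\[
K_\tau=\{X:|C_lX|\le e^{\tau_l}\text{ for all }l\}
\]
is a symmetric convex body. For every unit vector $e\in\R^d$ we have $h_{K_\tau}(C_l^\top e)\le e^{\tau_l}$. Thus the body formed from $K_\tau$ and $K_{\tau'}$ in Theorem~\ref{thm:logBM} lies in $K_{(1-\theta)\tau+\theta\tau'}$. It follows that $\tau\mapsto\vol K_\tau$ is log-concave.

\textbf{Mixtures.} Call $\psi$ \emph{elementary} if $\psi(r)=\nu([\log r,\infty))$ for a probability measure $\nu$ on $\R$ that is a point mass or has a log-concave density. For elementary $\psi_1,\dots,\psi_M$, Tonelli's theorem gives
\[
\int\prod_l\psi_l(e^{-s_l}|C_lX|)\dd X=\int\vol K_{\tau+s}\,\prod_l\nu_l(\mathrm d\tau_l)\,.
\]
By Pr\'ekopa's theorem, this is log-concave in $s$. The functions
\[
e^{-r^2}\,,\qquad\min\{1,(\rho/r)^\kappa\}\,,\qquad\mathbf 1_{r\le\rho}\qquad(\rho,\kappa>0)
\]
are elementary. The first two have mixing densities $2\exp(2\tau-e^{2\tau})$ and $\kappa\rho^\kappa e^{-\kappa\tau}\mathbf 1_{\tau\ge\log\rho}$, and the third comes from a point mass. The maps $C_l$ may be repeated. Taking $s_l=a_j/2$ on the Gaussian factors and $s_l=0$ on the others proves the proposition whenever $\varphi$ is a constant times a finite product of elementary functions.

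\textbf{Approximation.} The function $w(s)=-\log\varphi(e^s)$ is convex and nondecreasing. For some $s_*\in(-\infty,\infty]$, it is finite below $s_*$ and infinite above $s_*$. Given $s_0<\dots<s_J<s_*$, let $\tilde w$ equal $w(s_0)$ on $(-\infty,s_0]$, interpolate $w$ linearly between the points $s_i$, and equal $+\infty$ on $(s_J,\infty)$. Then $\tilde w\ge w$, and
\[
\tilde w(s)=w(s_0)+\sum_{i<J}\kappa_i\,(s-s_i)_+\quad\text{for }s\le s_J\,,\qquad\text{with all }\kappa_i\ge0\,.
\]
So $\tilde\varphi(r)=e^{-\tilde w(\log r)}$ is a constant times a finite product of elementary functions, and $\tilde\varphi\le\varphi$. As the grids become finer and exhaust $(-\infty,s_*)$, we have $\tilde\varphi(r)\to\varphi(r)$ for all $r>0$ other than $e^{s_*}$. Each $B_i$ is surjective, so the integrands converge almost everywhere. By dominated convergence, $I$ is a pointwise limit of log-concave functions.
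\end{proof}

\section{Proofs for Section~\ref{sec:tensor}}\label{app:tensor}

\begin{proof}[Proof of Lemma~\ref{lem:first}]
Let $U_\pi$ be the unitary operator on $L^2(\Omega^{4n})$ that permutes $y_{i,1},\dots,y_{i,n}$ according to $\pi_i$, for each $i$. Then $Z_\pi(T)=\langle T^{\otimes n},U_\pi T^{\otimes n}\rangle$. The average $P_n=\E_nU_\pi$ is an orthogonal projection, so
\[
\E_nZ_\pi(T)=\|P_nT^{\otimes n}\|_2^2\,.
\]
For unit vectors $g_i$, the unit vector $(g_1\otimes\dots\otimes g_4)^{\otimes n}$ lies in the range of $P_n$. Pairing with it gives $\|P_nT^{\otimes n}\|_2\ge\inj T^n$.

For the upper bound, fix $\varepsilon>0$. Choose a complex subspace $F\subset L^2(\Omega)$ of finite dimension $D$ such that the orthogonal projection $T'$ of $T$ onto $F^{\otimes4}$ satisfies $\|T-T'\|_2\le\varepsilon$. Note that $\inj{T'}\le\inj T$. By Schur's lemma, the projection of $F^{\otimes k}$ onto its symmetric subspace equals
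\[
\binom{k+D-1}{k}\int|g^{\otimes k}\rangle\langle g^{\otimes k}|\dd g\,,
\]
where $g$ is uniform on the unit sphere of $F$. The binomial coefficient is at most $(k+1)^D$. Using this formula in each of the four groups of variables yields $\|P_kT'^{\otimes k}\|_2\le(k+1)^{2D}\inj T^k$.

Now expand $T^{\otimes n}=(T'+(T-T'))^{\otimes n}$. Reordering the $n$ factors of a term does not change its image under $P_n$, and $P_n=P_n(P_k\otimes\mathrm{Id})$. Therefore
\[
\|P_nT^{\otimes n}\|_2\le\sum_{k=0}^n\binom nk\|P_kT'^{\otimes k}\|_2\,\varepsilon^{n-k}\le(n+1)^{2D}(\inj T+\varepsilon)^n\,.
\]
Take $n$th roots, let $n\to\infty$, and then let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mult}]
The first identity is Tonelli's theorem. In the second, product test functions give the inequality $\ge$. Conversely, let $g_i\ge0$ be unit vectors in $L^2(\Omega\times\Omega')$. Since $T\ge0$,
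\[
\int T(y)\int T'(y')\prod_ig_i(y_i,y_i')\dd y'\dd y\le\inj{T'}\int T(y)\prod_i\|g_i(y_i,\cdot)\|_2\dd y\le\inj{T'}\inj T\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
We may assume that $s=\inj{T_0}\inj{T_1}$ is positive. Put $Y=Z_\pi(T_0)Z_\pi(T_1)$. Apply Lemmas~\ref{lem:first} and~\ref{lem:mult} to $T_0\boxtimes T_1$ and to its $\boxtimes$-square. This gives
\[
(\E_nY)^{1/(2n)}\to s\,,\qquad(\E_nY^2)^{1/(2n)}\to s^2\,.
\]
By H\"older's inequality, $\E_nY\le(\E_nY^{1/2})^{2/3}(\E_nY^2)^{1/3}$. Together with the hypothesis, this gives
\[
\E_nZ_\pi(T)\ge\E_nY^{1/2}\ge(\E_nY)^{3/2}\,(\E_nY^2)^{-1/2}\,.
\]
Taking $(2n)$th roots and passing to the limit, we obtain $\inj T\ge s^{3/2}s^{-1}=s^{1/2}$.
\end{proof}

\section{Proofs for Section~\ref{sec:hartree}}\label{app:hartree}

\subsection{Concavity}

\begin{proof}[Proof of Proposition~\ref{prop:concave}]
Choose $t_0,C>0$ with $t_0|\chi''(b)|\le e^b/2$ and $\chi'(b)^2\le Ce^b$ for all $b$. The function
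\begin{equation}\label{eq:weight}
(b,t)\mapsto-e^b+t\chi(b)-Ct^2
\end{equation}
then has negative semidefinite Hessian on $\R\times(-t_0,t_0)$.

\textbf{Truncated tensors.} For $L\ge1$, let $R^L_{\ell,t}$ be the kernel~\eqref{eq:kernel} with $a$ restricted to $[-L,L]$. Define a nonnegative tensor on $\Omega=\R^d$ by
\begin{align*}
T^L_{\ell,t}(y)=e^{-2Ct^2}\iint&e^{-(|x|^2+|x'|^2)/L}\,\Phi(x-x')\\
&\times R^L_{\ell,t}(x-y_1)\,R^L_{\ell,t}(x-y_2)\,R^L_{\ell,0}(x'-y_3)\,R^L_{\ell,0}(x'-y_4)\dd x\dd x'\,.
\end{align*}
The weight on the first line is integrable, and $R^L_{\ell,t}\in L^2$. Hence $T^L_{\ell,t}\in L^2$ by Minkowski's inequality.

\textbf{Contractions.} Insert this definition and~\eqref{eq:kernel} into $Z_\pi(T^L_{\ell,t})$. There are $2n$ copies of the tensor, each with four kernels, so
\[
Z_\pi(T^L_{\ell,t})=\int_{[-L,L]^{8n}}w(a,\ell,t)\,I_\pi(a)\dd a\,.
\]
Here $w$ collects the constants, the first exponential in~\eqref{eq:kernel} for each kernel, and one factor $e^{-Ct^2}$ for each kernel that depends on $t$. By the concavity of~\eqref{eq:weight}, $w$ is jointly log-concave.

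The factor $I_\pi(a)$ is the integral over all positions $x,x',y$, and it does not depend on $(\ell,t)$. It has the form in Proposition~\ref{prop:graph}. The maps $B_i$ are the differences $x-x'$. The maps $A_j$ are the half-differences $(x-y)/2$ and $(x'-y)/2$, together with the maps $x/\sqrt L$ and $x'/\sqrt L$, whose parameters are frozen at $0$. These $A_j$ have trivial common kernel. The integral is finite for all parameter values, as one sees by integrating the $y$ variables first. Thus $I_\pi$ is log-concave. By Pr\'ekopa's theorem, $Z_\pi(T^L_{\ell,t})$ is log-concave in $(\ell,t)$. Theorem~\ref{thm:transfer} now shows that $\log\inj{T^L_{\ell,t}}$ is midpoint concave.

\textbf{Removing the truncation.} By monotone convergence, as $L\to\infty$,
\[
\inj{T^L_{\ell,t}}\uparrow e^{-2Ct^2}\sup\iint(u_1u_2)(x)\,\Phi(x-x')\,(u_3u_4)(x')\dd x\dd x'\,.
\]
The supremum is over $u_i=R_{\ell,t}\,g_i$ for $i\le2$ and $u_i=R_{\ell,0}\,g_i$ for $i\ge3$, with unit vectors $g_i\ge0$. By Cauchy--Schwarz, the integral is at most $Q(u_1,u_3)^{1/2}Q(u_2,u_4)^{1/2}\le\Sigma(\ell,t)$. Taking $g_1=g_2$ and $g_3=g_4$, and using $|R_{\ell,t}\,g|\le R_{\ell,t}|g|$, shows that the supremum equals $\Sigma(\ell,t)$.

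Hence $\sigma$ is midpoint concave. It is locally bounded, because $S$ is monotone and $|\log\Sigma(\ell,t)-\log S(e^\ell)|\le2|t|\,\|\chi\|_\infty$. So it is concave.
\end{proof}

\subsection{Fixed frequency}

\begin{proof}[Proof of Lemma~\ref{lem:gradient}]
Let $(u,v)$ be a maximizing pair at $\lambda=e^\ell$, and put $g=H_\lambda^{1/2}u$ and $h=H_\lambda^{1/2}v$. The function
\[
J(\ell',t)=\log Q(R_{\ell',t}\,g,R_{\ell',0}\,h)-2Ct^2
\]
satisfies $J\le\sigma$, with equality at $(\ell,0)$. By~\eqref{eq:EL}, the derivative of $\log Q$ at $(u,v)$ in a direction $(\dot u,\dot v)$ is $2\re\langle\dot u,u\rangle_\lambda+2\re\langle\dot v,v\rangle_\lambda$. Varying $\ell'$ gives $\dot u=-\frac\lambda2H_\lambda^{-1}u$ and $\dot v=-\frac\lambda2H_\lambda^{-1}v$. Varying $t$ gives $\dot u=\dot m(H_\lambda/\lambda)u$ and $\dot v=0$. So the partial derivatives of $J$ at $(\ell,0)$ are the stated expressions.

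Every supporting plane of $\sigma$ at $(\ell,0)$ also touches $J$ from above, and therefore has these slopes. A concave function with a unique supporting plane at an interior point is differentiable there.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:identify}]
(a) By Fubini's theorem and continuity in $b$, we have $\int\omega^{1/2}e^{-s\omega}\,\mu(\mathrm d\omega)=0$ for all $s=e^b>0$. Uniqueness for the Laplace transform gives $\mu=0$.

(b) The Fourier transform of a profile is real, radial, real-analytic, and positive at the origin. By radial symmetry, $\mu_u^\lambda=\mu_w^\lambda$ gives $\hat u^2=\hat w^2$. Thus $\hat u=\hat w$ near the origin, and hence everywhere.

(c) In the same way, $\hat u\hat\eta=0$ almost everywhere. The zero set of $\hat u$ has measure zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:freq}]
Fix $\lambda$ and write $S=S(\lambda)$. By Lemmas~\ref{lem:gradient} and~\ref{lem:identify}(a), the measure $\mu_u^\lambda$ is the same for all maximizing pairs $(u,v)$. Lemma~\ref{lem:pairs} provides a maximizing pair $(u_0,v_0)$ of symmetric decreasing profiles. Since $(v_0,u_0)$ is also maximizing, Lemma~\ref{lem:identify}(b) gives $u_0=v_0$. By~\eqref{eq:EL}, $u_\lambda=S^{-1/2}u_0$ solves~\eqref{eq:hartree}. It is positive because $H_\lambda^{-1}$ has a positive kernel.

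Every nonzero solution $w$ of~\eqref{eq:hartree} satisfies $\|w\|_\lambda^2=Q(w,w)\le S\|w\|_\lambda^4$. Its action is therefore $\frac14\|w\|_\lambda^2\ge1/(4S)$, and $u_\lambda$ attains this bound. So the ground states of frequency $\lambda$ are exactly the functions $S^{-1/2}u$ for which $(u,u)$ is a maximizing pair.

Let $(u,u)$ be such a pair. Then $(u^*,u^*)$ is also maximizing, so $u^*=u_0$ by Lemmas~\ref{lem:pairs} and~\ref{lem:identify}(b). Furthermore,
\[
\langle u,e^\Delta u\rangle=\int\frac{e^{-\lambda(\omega-1)}}{\lambda\omega}\,\mu_u^\lambda(\mathrm d\omega)=\langle u_0,e^\Delta u_0\rangle\,.
\]
Thus equality holds throughout the chain $\langle u,e^\Delta u\rangle\le\langle|u|,e^\Delta|u|\rangle\le\langle u^*,e^\Delta u^*\rangle$. The first equality forces $u$ to have constant phase, since the heat kernel is positive. By strict rearrangement, the second forces $|u|$ to be a translate of $u_0$.
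\end{proof}

\subsection{Nondegeneracy}

\begin{proof}[Proof of Theorem~\ref{thm:nondeg}]
All functions in this proof are real. Write $u=u_\lambda$, $H=H_\lambda$, $S=S(\lambda)$ and $V=\Phi*u^2$. Set $W\eta=V\eta+2u\,\Phi*(u\eta)$, so that $L_+=H-W$. Recall that $Hu=Vu$ and $Q(u,u)=\|u\|_\lambda^2=1/S$.

\textbf{Translations.} Let $u_h=u(\cdot+he)$ for a unit vector $e$, and $w=(u_h-u)/h$. Then
\[
Hw=(\Phi*u_h^2)\,w+u\,\Phi*((u_h+u)w)\,.
\]
Test this with $w$ and use~\eqref{eq:young}. Since $q$ is subcritical, interpolation gives
\[
\|w\|_\lambda^2\le c\,(\|w\|_q^2+\|w\|_2^2)\le\tfrac12\|w\|_\lambda^2+c'\|w\|_2^2\,,
\]
with constants independent of $h$. As $\|w\|_2\le\|\nabla u\|_2$, we get $u\in H^2$. Letting $h\to0$ gives $L_+\partial_eu=0$.

\textbf{Second variation.} If $\langle\eta,u\rangle_\lambda=0$ and $u_s=u+s\eta$, then $Q(u_s,u_s)=1/S+2s^2\langle W\eta,\eta\rangle+O(s^3)$. Hence
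\begin{equation}\label{eq:second}
\log\frac{Q(u_s,u_s)}{\|u_s\|_\lambda^4}=\log S-2S\,\langle L_+\eta,\eta\rangle\,s^2+O(s^3)\,.
\end{equation}
In particular, $\langle L_+\eta,\eta\rangle\ge0$ for all such $\eta$.

\textbf{Reduction to radial functions.} Fix a unit vector $e$, let $\Pi=\{x:x\cdot e>0\}$, and let $\bar y$ be the reflection of $y$ in $\partial\Pi$. Call $\eta$ odd if $\eta(\bar y)=-\eta(y)$. The operator $L_+$ commutes with this reflection, and it is nonnegative on odd functions by~\eqref{eq:second}. On odd functions, convolution with a symmetric decreasing kernel $k$ acts in $\Pi$ through the kernel $k(x-y)-k(x-\bar y)\ge0$. For the kernel of $H^{-1}$, this inequality is strict.

Let $\eta\in\ker L_+$ be odd, and put $\eta^\sharp=\operatorname{sign}(x\cdot e)\,|\eta|$. Then $\|\eta^\sharp\|_\lambda=\|\eta\|_\lambda$ and $\langle W\eta^\sharp,\eta^\sharp\rangle\ge\langle W\eta,\eta\rangle$. Nonnegativity on odd functions gives $\eta^\sharp\in\ker L_+$. Each of the two functions $\zeta=\eta^\sharp\pm\eta$ is nonnegative on $\Pi$ and satisfies $\zeta=H^{-1}W\zeta$. So each is either zero or positive almost everywhere on $\Pi$. Their product vanishes, and so $\eta$ is zero or has one strict sign on $\Pi$. Two such nonzero functions cannot be orthogonal in $L^2$. The odd part of $\ker L_+$ is therefore spanned by $\partial_eu$.

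Now let $\eta\in\ker L_+$ be $L^2$-orthogonal to all $\partial_iu$. For every $e$, its odd part is a multiple of $\partial_eu$ and is orthogonal to $\partial_eu$. So $\eta$ is invariant under all reflections, that is, radial. It remains to show that $\eta=0$.

\textbf{Radial functions.} Since $L_+u=-2Hu$, we have $\langle\eta,u\rangle_\lambda=0$. Fix $\chi$, put $u_s=u+s\eta$, and consider
\[
j(s,t)=\log\frac{Q(m_t(H/\lambda)u_s,\,u_s)}{\|u_s\|_\lambda^4}-2Ct^2\,,
\]
which is smooth near the origin. With $\ell=\log\lambda$, the definition of $\sigma$ and its concavity give
\[
j(s,t)\le\sigma(\ell,t)\le\sigma(\ell,0)+t\,\partial_t\sigma(\ell,0)\,,
\]
with equality at $(0,0)$. So the Hessian of $j$ at the origin is negative semidefinite. Its entry $\partial_s^2j$ vanishes by~\eqref{eq:second}, and therefore $\partial_s\partial_tj(0,0)=0$.

Let $M=\dot m(H/\lambda)$. At the origin, the numerator in $j$ equals $1/S$ and has zero $s$-derivative. Its $t$-derivative at $t=0$ is $2\langle Mu_s,(\Phi*u_s^2)u_s\rangle$. Using $Vu=Hu$ and $W\eta=H\eta$, we find
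\[
0=\partial_s\partial_tj(0,0)=2S\,\bigl(\langle M\eta,Vu\rangle+\langle Mu,W\eta\rangle\bigr)=4S\int\dot m\dd\mu^\lambda_{u,\eta}\,.
\]
This holds for every $\chi$. Parts (a) and (c) of Lemma~\ref{lem:identify} give $\eta=0$.
\end{proof}

\subsection{Fixed mass}

\begin{proof}[Proof of Theorem~\ref{thm:mass}]
Every solution $w$ of~\eqref{eq:hartree} satisfies $Q(w,w)=\|\nabla w\|_2^2+\lambda\|w\|_2^2$, and so
\begin{equation}\label{eq:energy}
4\,\cE(w)=\|\nabla w\|_2^2-\lambda\|w\|_2^2\,.
\end{equation}
In particular, $4\,\cE(u_\lambda)=(1-2\beta(\lambda))/S(\lambda)$.

\textbf{From mass to frequency.} This step is standard; compare~\cite{DST}. Let $w$ be a ground state of mass $N$, with Lagrange multiplier $\lambda$. Spreading out a fixed function by dilation shows that $\cE(w)\le0$. Then~\eqref{eq:energy} gives $\lambda>0$. Let $v$ be the positive multiple of $u_\lambda$ with mass $N$. We have
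\[
\cE(w)+\frac{\lambda N}2\le\cE(v)+\frac{\lambda N}2=\frac12\|v\|_\lambda^2-\frac{S(\lambda)}4\|v\|_\lambda^4\le\frac1{4S(\lambda)}\,.
\]
The right-hand side is the least action. So $w=u_\lambda$ up to phase and translation, by Theorem~\ref{thm:freq}.

\textbf{From frequency to mass.} Suppose that $\|u_\lambda\|_2^2=N$ and $\cE(u_\lambda)\le0$. Then $\gamma=2-2\beta(\lambda)$ lies in $(0,1]$, and $\|\nabla u_\lambda\|_2^2=\gamma/(2S(\lambda))$. Let $v$ have mass $N$ and put $\kappa=\|\nabla v\|_2^2/\|\nabla u_\lambda\|_2^2$, so that $\|v\|_{\kappa\lambda}^2=\kappa/S(\lambda)$. Concavity and~\eqref{eq:beta} give $S(\kappa\lambda)\le\kappa^{-2\beta(\lambda)}S(\lambda)$. Hence $Q(v,v)\le\kappa^\gamma/S(\lambda)$, and
\[
\cE(v)\ge\frac{\gamma\kappa-\kappa^\gamma}{4S(\lambda)}\ge\frac{\gamma-1}{4S(\lambda)}=\cE(u_\lambda)\,.
\]
This completes the proof of the first assertion.

\textbf{Comparing two frequencies.} Suppose that $u_\lambda$ and $u_{\lambda'}$, with $\lambda<\lambda'$, are both ground states of mass $N$. Let $E\le0$ be their common energy. By~\eqref{eq:energy},
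\[
\frac1{\beta(\lambda)}=2+\frac{4E}{\lambda N}\,,\qquad\frac1{\beta(\lambda')}=2+\frac{4E}{\lambda'N}\,.
\]
If $E<0$, then $\beta(\lambda')<\beta(\lambda)$, which contradicts monotonicity. So $E=0$ and $\beta=1/2$ on $[\lambda,\lambda']$. Consequently, $\sigma(\cdot,0)$ is affine between $\ell=\log\lambda$ and $\ell'=\log\lambda'$.

For every $\chi$, the tangent plane of $\sigma$ at $(\ell,0)$ thus also supports $\sigma$ at $(\ell',0)$. Hence $\partial_t\sigma(\ell,0)=\partial_t\sigma(\ell',0)$. By Lemmas~\ref{lem:gradient} and~\ref{lem:identify}(a), the measures $\mu^\lambda_{u_\lambda}$ and $\mu^{\lambda'}_{u_{\lambda'}}$ are proportional. Put $\theta=(\lambda'/\lambda)^{1/2}>1$. A change of variables shows that $\mu^{\lambda'}_{u_\lambda(\theta\,\cdot)}$ is also proportional to $\mu^\lambda_{u_\lambda}$. Lemma~\ref{lem:identify}(b) and the equality of the masses now give
\begin{equation}\label{eq:dilate}
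u_{\lambda'}=\theta^{d/2}\,u_\lambda(\theta\,\cdot)\,.
\end{equation}
This proves the third assertion. For the second, we must show that~\eqref{eq:dilate} forces $\Phi$ to be a multiple of $|x|^{-2}$.

\textbf{Identifying the kernel.} Insert~\eqref{eq:dilate} into~\eqref{eq:hartree} and divide by the positive solution. The result is
\[
\Psi*u_\lambda^2=0\quad\text{almost everywhere}\,,\qquad\text{where }\Psi=\Phi(\cdot/\theta)-\theta^2\,\Phi\,.
\]
By $(\mathsf{GC})$, the ratio $\varphi(r/\theta)/\varphi(r)$ is nondecreasing on $\{\varphi>0\}$, while $\Psi\ge0$ where $\Phi=0$. So there is $r_0\in[0,\infty]$ with $\Psi\le0$ for $|x|<r_0$ and $\Psi\ge0$ for $|x|>r_0$.

If $r_0$ is $0$ or $\infty$, then $\Psi$ has one sign and must vanish almost everywhere. Otherwise $\Psi_-$ is integrable, and integrating $\Psi_+*u_\lambda^2=\Psi_-*u_\lambda^2$ shows that $\Psi\in L^1$ and $\int\Psi=0$. The function $k=u_\lambda^2*e^{-|x|^2}$ is bounded, radial and strictly decreasing. Let $k_0$ be its value at radius $r_0$. Then
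\[
0=\int(\Psi*u_\lambda^2)\,e^{-|x|^2}\dd x=\int\Psi\,(k-k_0)\dd x\,.
\]
The last integrand is nonpositive, so again $\Psi=0$ almost everywhere.

It follows that $\varphi>0$ everywhere and that the concave function $s\mapsto\log\varphi(e^s)+2s$ has period $\log\theta$. It is therefore constant, which means that $\Phi$ is a multiple of $|x|^{-2}$.
\end{proof}

\end{document}
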